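# Positive graphs are symmetric, and the classification of graph norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the positive graph conjecture: a graph has nonnegative density in every real kernel if and only if it consists of two copies of a graph glued along an independent set. The same holds for uniform hypergraphs, and there is an analogue for arbitrary systems of linear equations. We then classify the weakly norming and the norming graphs, solving a problem of Lovász and Hatami. The main tool extends the "canceling partition" criterion for a single linear equation to multilinear forms that are multiplicative under tensor products.

## 1. Introduction

Graphs are finite and simple and have at least one edge. A *kernel* is a bounded symmetric measurable function $f:[0,1]^2\to\mathbb R$. For a graph $H=(V,E)$ with $m$ edges, put
$$t_H(f)=\int\prod_{uv\in E}f(x_u,x_v)\,dx .$$
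We call $H$ *positive* if $t_H(f)\ge0$ for every kernel $f$.

A *cut involution* is an automorphism $\sigma$ with $\sigma^2=\mathrm{id}$ for which there is a partition $V=L\cup R\cup S$ such that $S$ is the fixed set of $\sigma$, $\sigma L=R$, and no edge meets both $L$ and $R$. We call $L,R$ *halves* of $\sigma$; they need not be unique. The involution is *stable* if $S$ contains no edge, or equivalently if $\sigma$ fixes no edge. These definitions apply equally to $r$-uniform hypergraphs, with symmetric kernels in $r$ variables.

### Positive graphs

Lovász [11] asked which graphs are positive. Antolín Camarena, Csóka, Hubai, Lippner and Lovász [1] conjectured that they are exactly the graphs with a stable involution. The best previous results are as follows.

- The conjecture holds for trees, and for all but at most one graph on at most ten vertices [1].
- For odd $r\ge3$, an $r$-uniform hypergraph is positive exactly when its incidence graph is (Sidorenko [13]).
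- Every connected positive graph has a vertex of even degree (Conlon, Lee and Versteegen [3]).
- The analogue for matrix words holds (Garbe and Wei [6], 2026). That paper records the graph conjecture as open.

**Theorem A.** *A graph, or a uniform hypergraph, is positive if and only if it has a stable involution.*

### Graph norms

A graph $H$ is *weakly norming* if $t_H(|f|)^{1/m}$ is a norm. It is *(semi)norming* if $|t_H(f)|^{1/m}$ is a (semi)norm. Lovász [11] and Hatami [7] asked for a characterisation of these graphs. Garbe, Hladký and Lee [5] reduced the problem to connected graphs, and Sidorenko [12] proved that edge-transitivity is necessary.

Let $W$ be a finite reflection group, and let $W_I,W_J$ be generated by subsets $I,J$ of a system of simple reflections. The bipartite graph with sides $W/W_I$ and $W/W_J$ and edges $(wW_I,wW_J)$ is a *reflection graph*. It is a *stable reflection graph* if $W_I\cap W_J=1$. Conlon and Lee [2, Theorems 1.2 and 1.3] proved that reflection graphs are weakly norming and that stable reflection graphs are seminorming. They also proposed conjectural criteria in terms of cut involutions [2, §6].

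**Theorem B.** *For a connected graph $H$ the following are equivalent.*

1. *$H$ is weakly norming.*
2. *$H$ is bipartite and its cut involutions generate an edge-transitive group.*
3. *$H$ is a reflection graph.*

Two vertices are *twins* if they have the same neighbourhood.

**Theorem C.** *A connected graph is seminorming if and only if it is bipartite, its stable involutions generate an edge-transitive group, and every twin class has size one or even size. It is norming if and only if, in addition, it is not a star.*

Two conjectured answers for norming graphs turn out to be false (§7). The twin condition cannot be dropped, contrary to [2, Conjecture 6.3] as stated in [10]. Also, a norming graph need not be a stable reflection graph, contrary to a conjecture of Conlon [10, Conjecture 1.4].

### Linear systems

Let $\mathcal R$ be $\mathbb F_q$ or $\mathbb Z/N\mathbb Z$, and let $M$ be a matrix over $\mathcal R$ with $d$ columns. For $f:\mathcal R^n\to\mathbb R$, let $t_M(f)$ be the average of $\prod_i f(x_i)$ over the solutions $x\in(\mathcal R^n)^d$ of $Mx=0$. Let $U$ be the quotient of $\mathcal R^d$ by the row space of $M$, and let $u_1,\dots,u_d$ be the images of the standard basis. Write $U_F=\langle u_i:i\in F\rangle$.

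**Theorem D.** *We have $t_M(f)\ge0$ for all $n$ and $f$ if and only if there are a partition $[d]=F\sqcup F'$, a bijection $\pi:F'\to F$, and an isomorphism $U_{F'}\to U_F$ that sends each $u_i$ to $u_{\pi i}$ and fixes $U_F\cap U_{F'}$ pointwise.*

For one equation with invertible coefficients, this condition says that the coefficients split into pairs with sum zero. That is the canceling partition condition of Fox, Pham and Zhao [4] and Versteegen [14].

### Method and credit

The starting point is Versteegen's argument [14], which refines that of [4]. If there is no canceling partition, a suitable one-parameter family of test functions turns the count into an exponential sum with no constant term. Such a sum has mean zero, so it is negative somewhere. In Proposition 2.3 we run this argument with a tensor exponent as the parameter. Proposition 2.2 supplies the pairs to which it is applied.

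We also use the following ideas from earlier work:

- random signs and the refinement of positive partitions [1];
- tensor powers [7], and their axiomatic treatment with generic dominant terms [10];
- Hessians of densities [9];
- perturbation of Hatami's inequality [12];
- folding [2].

## 2. Canceling partitions for multiplicative forms

Let $E$ be a finite set. A *multiplicative form* on $E$ consists of a family of finite-dimensional real vector spaces $X$ with the following structure.

- Each $X$ has a closed convex cone $X^+$ with nonempty interior, an element $\mathbf 1\in X^+$, and a multilinear map $\Lambda:X^E\to\mathbb R$ with $\Lambda(\mathbf 1,\dots,\mathbf 1)=1$.
- For any two spaces there is a bilinear map $\otimes$ into a third. It sends pairs of cone elements into the cone and satisfies
$$\Lambda\big((f_e\otimes g_e)_e\big)=\Lambda\big((f_e)_e\big)\,\Lambda\big((g_e)_e\big).$$

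By tensoring with $\mathbf 1$, finitely many inputs from different spaces can be moved into one space without changing any value of $\Lambda$.

The main example comes from an $r$-uniform hypergraph $(V,E)$. For each nonempty finite set $\Omega$, let $X$ be the space of symmetric functions on $\Omega^r$, let $X^+$ be the nonnegative ones, and put
$$\Lambda\big((f_e)_e\big)=\mathbb E_{x\in\Omega^V}\prod_{e\in E}f_e(x_e).$$
These functions can be viewed as step kernels.

A *pattern* is a partition of $E$ in which each class is declared *free* or *restricted*. It is *positive* if, in every space, $\Lambda((f_e))\ge0$ whenever $f_e$ is constant on each class and lies in $X^+$ on the restricted classes. A *refinement* of a pattern is obtained by splitting classes, with the parts inheriting their type, and by making some restricted classes free.

**Lemma 2.1 (isolation).** *Let $K$ be a finite set of variables, each free or restricted. Call $x\in X^K$ admissible if its restricted coordinates lie in $X^+$. Given maps $\kappa_1,\dots,\kappa_s:E\to K$, put $P_j(x)=\Lambda((x_{\kappa_j(e)})_e)$. Suppose that $\sum_jP_j\ge0$ at all admissible points of all spaces.*

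*Then some $P_j$ is nonnegative at all admissible points of all spaces. If some admissible $y$ satisfies*
$$\max_{j\in J}|P_j(y)|>\max_{j\notin J}|P_j(y)|$$
*for a set of indices $J$, then we can take $j\in J$.*

*Proof.* Write $i\sim j$ if $P_i=P_j$ on every space. Each $P_i$ equals $1$ at $(\mathbf1,\dots,\mathbf1)$, so neither $P_i$ nor $P_i+P_j$ is the zero polynomial. We may therefore work in one space $X$, containing $y$ if it is given, on which all $P_i$ and all $P_i^2-P_j^2$ with $i\not\sim j$ are nonzero polynomials.

The admissible points form a convex set with nonempty interior. Hence those at which none of these polynomials vanishes are dense in it. Take $y$ to be such a point, keeping the strict inequality if one is given. Let $j$ maximise $|P_j(y)|$; if $J$ is given, then $j\in J$.

For any admissible $x$ in any space, the coordinatewise product $y^{\otimes2n}\otimes x$ is admissible. Thus
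$$\sum_i\left(\frac{P_i(y)}{P_j(y)}\right)^{2n}P_i(x)\ge0 .$$
Letting $n\to\infty$ gives $|\{i:i\sim j\}|\,P_j(x)\ge0$. ∎

**Proposition 2.2 (pairing).** *Every positive pattern has a positive refinement in which each class is a free pair or a restricted singleton.*

*Proof.* Choose a positive refinement with as many classes as possible and, subject to this, as many free classes as possible. It has no free singleton, since we could put $-\mathbf 1$ there and $\mathbf1$ elsewhere.

Suppose that a class $C$ has size $k\ge2$ and is not a free pair. Let $X_C=X$ if $C$ is free, and $X_C=X^+$ otherwise. For $D\subseteq C$, let $P_D(x,y,z)$ be the value of $\Lambda$ with $x$ on $D$, $y$ on $C\setminus D$, and an admissible assignment $z$ on the other classes. Write $Q_z(x)$ for the value with $x$ on all of $C$. For $x,y\in X_C$,
$$\sum_{D\subseteq C}P_D(x,y,z)=Q_z(x+y)\ge0 .$$

By maximality, no $P_D$ with $\emptyset\ne D\ne C$ is nonnegative at all admissible points. Lemma 2.1 therefore forces
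$$|P_D(x,y,z)|\le\max\{Q_z(x),Q_z(y)\}\qquad(x,y\in X_C,\ D\subseteq C).$$
Expanding multilinearly, we obtain
$$Q_z(\lambda x+(1-\lambda)y)\le\max\{Q_z(x),Q_z(y)\}\qquad(0\le\lambda\le1).\tag{1}$$

If $a>Q_z(x)^{1/k}$ and $b>Q_z(y)^{1/k}$, then (1), applied to $x/a$ and $y/b$ with $\lambda=a/(a+b)$, gives $Q_z(x+y)<(a+b)^k$. So $Q_z^{1/k}$ is subadditive and positively homogeneous. Hence it is convex on $X_C$, and so is $Q_z$.

The second derivative of $Q_z$ at an interior point $y$ of $X_C$ is therefore nonnegative in every direction $x\in X$. By continuity,
$$\sum_{D\subseteq C,\ |D|=2}P_D(x,y,z)\ge0\qquad(x\in X,\ y\in X_C).$$
By Lemma 2.1, one summand is always nonnegative, with $x$ free. If $k\ge3$, this splits $C$. If $k=2$, it makes the restricted class $C$ free. Both contradict maximality. ∎

**Proposition 2.3 (cancellation).** *Suppose that a positive pattern consists of free pairs and restricted singletons. Let $\pi$ be the involution of $E$ that exchanges the members of every pair and fixes the singletons. Then, for all inputs in all spaces,*
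$$\Lambda\big((f_{\pi e})_e\big)=\Lambda\big((f_e)_e\big).\tag{2}$$

*Proof.* Suppose that the difference $\Delta$ of the two sides is a nonzero multilinear form on some $X$. Extend $\Lambda$ and $\otimes$ complex-multilinearly.

Choose $g_i\in X\oplus\sqrt{-1}\,X$ for each pair $i$, and $z_e\in X^+$ for each singleton $e$. A *transversal* is a set $F$ consisting of one element from each pair. Let $Z_F$ be the value of $\Lambda$ with $g_i$ on the member of pair $i$ that lies in $F$, with $\overline{g_i}$ on its partner, and with $z_e$ on each singleton. Then $\overline{Z_F}=Z_{\pi F}$.

Thus $\overline{Z_F}-Z_F$ is $\Delta$ evaluated at these inputs. It is a nonzero polynomial in $(\operatorname{Re}g,\operatorname{Im}g,z)$, because passing from $(\operatorname{Re}g,\operatorname{Im}g)$ to $(g,\bar g)$ is an invertible linear change of variables over $\mathbb C$. We can therefore choose $g,z$ so that no $Z_F$ is real.

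For $n\ge1$ and complex numbers $\omega_i$ of modulus one, put the real vector
$$\omega_ig_i^{\otimes n}+\overline{\omega_i}\,\overline{g_i}^{\,\otimes n}$$
on both members of pair $i$, and put $z_e^{\otimes n}$ on each singleton. The resulting value of $\Lambda$ is nonnegative. Averaging over independent uniform phases $\omega_i$ leaves exactly the transversal terms:
$$\sum_FZ_F^{\,n}\ge0\qquad(n\ge1).\tag{3}$$

Let $\mu=\max_F|Z_F|>0$ and
$$\psi(n)=\sum_{F:\,|Z_F|=\mu}(Z_F/\mu)^n .$$
This sequence is real and bounded, and (3) gives $\psi(n)\ge-o(1)$. No $Z_F/\mu$ equals $1$, so the Cesàro mean of $\psi$ is zero. It follows that $|\psi|$, and hence $|\psi|^2$, has Cesàro mean zero. But the mean of $|\psi|^2$ is the number of ordered pairs $(F,F')$ with $Z_F=Z_{F'}$ and $|Z_F|=\mu$, which is positive. This is a contradiction. ∎

## 3. Proof of the positive graph conjecture

We prove a coloured version, which is also needed for graph norms.

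**Theorem 3.1.** *A pattern on the edges of a uniform hypergraph $H$ is positive if and only if $H$ has a cut involution, possibly the identity, that preserves every class and fixes no edge of a free class.*

*Proof.* Given such an involution, all edges inside $S$ are restricted, and
$$\Lambda=\mathbb E_{x_S}\Bigg[\prod_{e\subseteq S}f_e(x_e)\ \Big(\mathbb E_{x_L}\prod_{e\cap L\ne\emptyset}f_e(x_e)\Big)^2\Bigg]\ge0 .\tag{4}$$

For the converse, Proposition 2.2 lets us assume that the classes are free pairs $\{e_i,e_i'\}$ and restricted singletons. Let $E_0$ be the set of singleton edges, and let $\pi$ be as in Proposition 2.3. We construct a cut involution that induces $\pi$.

*Step 1: an endomorphism that collapses every pair.* Take $\Omega=V$, and let $\delta_e$ be the indicator function of the orderings of the edge $e$. For signs $\varepsilon_i=\pm1$, put $\delta_{e_i}+\varepsilon_i\delta_{e_i'}$ on pair $i$, and put $\delta_e$ on each $e\in E_0$. Then
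$$|V|^{|V|}\Lambda=\sum_\varphi\ \prod_{i:\ \varphi(e_i)\ne\varphi(e_i')}\varepsilon_i ,$$
where $\varphi$ ranges over the maps $V\to V$ with $\varphi(e)\in\{e,\pi e\}$ for every edge $e$.

This sum is always nonnegative. It is positive when all signs are $+1$, since the identity map occurs. So its average over the signs is positive, and some $\varphi$ satisfies $\varphi(e_i)=\varphi(e_i')$ for all $i$.

Let $F$ be the transversal formed by these common images. Then $\varphi(e)=\varphi(\pi e)=e$ for all $e\in F\cup E_0$. Replace $\varphi$ by an idempotent power of itself. This does not change its action on edges, and now $\varphi$ fixes its image pointwise.

*Step 2: the two parts have equal size.* Let $V_1$ be the union of the edges in $F\cup E_0$, and let $V_2$ be the union of those in $\pi F\cup E_0$. Then $\varphi$ fixes $V_1$ pointwise and maps $V_2$ onto $V_1$.

Take $\Omega=\{0,1\}$. Put the indicator of $(0,\dots,0)$ on $F\cup E_0$, and put $\mathbf1$ on $\pi F$. Identity (2) reads $2^{-|V_2|}=2^{-|V_1|}$. So $\varphi|_{V_2}$ is a bijection onto $V_1$ that fixes $V_1\cap V_2$ pointwise.

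*Step 3: the involution.* Set $L=V_1\setminus V_2$ and $R=V_2\setminus V_1$. Then $\varphi$ maps $R$ bijectively onto $L$. Let $\sigma$ be this bijection on $R$, its inverse on $L$, and the identity elsewhere.

The involution $\sigma$ agrees with $\varphi$ on $V_2$. Hence it fixes the edges in $E_0$ and exchanges $\pi e$ with $e$ for each $e\in F$. Every edge lies in $V_1$ or in $V_2$, so none meets both $L$ and $R$. Thus $\sigma$ is a cut involution inducing $\pi$. ∎

**Proof of Theorem A.** If $H$ is positive, apply Theorem 3.1 to the pattern with one free class. The converse is (4), which holds equally for kernels. ∎

## 4. Proof of Theorem D

Solutions of $Mx=0$ in $G=\mathcal R^n$ correspond to module homomorphisms $\varphi:U\to G$, through $x_i=\varphi(u_i)$. So
$$\Lambda(f_1,\dots,f_d)=\mathbb E_{\varphi\in\operatorname{Hom}(U,G)}\prod_if_i(\varphi(u_i))$$
is a multiplicative form on the spaces of real functions on the groups $\mathcal R^n$.

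Suppose that the isomorphism exists, and put $U_0=U_F\cap U_{F'}$. A homomorphism on $U$ is a pair of homomorphisms on $U_F$ and $U_{F'}$ that agree on $U_0$. Hence $t_M(f)$ is a positive multiple of
$$\sum_{\chi\in\operatorname{Hom}(U_0,G)}\Bigg(\sum_{\substack{\varphi\in\operatorname{Hom}(U_F,G)\\ \varphi|_{U_0}=\chi}}\ \prod_{i\in F}f(\varphi(u_i))\Bigg)^2\ge0 .$$

Conversely, suppose that $t_M\ge0$. Propositions 2.2 and 2.3 give a positive pattern of free pairs $\{i,\pi i\}$ that satisfies (2). Embed $U$ in some $\mathcal R^n$. On each pair put $\delta_{u_i}+\varepsilon\delta_{u_{\pi i}}$, where $\delta_u$ is the indicator of $u$ and each pair has its own sign $\varepsilon$.

As in Step 1 above, the average of $\Lambda$ over the signs is positive. This gives a transversal $F$ and a homomorphism $\varphi$ with $\varphi(u_i)=\varphi(u_{\pi i})=u_i$ for all $i\in F$. Put $F'=\pi F$. Then $\varphi$ fixes $U_F$ pointwise and maps $U_{F'}$ onto $U_F$.

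Now take $G=\mathcal R$, and put $\delta_0$ on $F$ and $\mathbf1$ on $F'$. Every finite $\mathcal R$-module $T$ satisfies $|\operatorname{Hom}(T,\mathcal R)|=|T|$, so $\Lambda=|U/U_F|/|U|=1/|U_F|$. By (2), $|U_F|=|U_{F'}|$. Thus $\varphi|_{U_{F'}}$ is the required isomorphism. ∎

## 5. Graph norms force many cut involutions

From now on $H$ is a connected graph and $t=t_H$. Theorems B and C are trivial for a single edge, so in this section $m\ge2$.

Suppose that $H$ is weakly norming or seminorming, and let $\|\cdot\|$ be the corresponding seminorm. Hatami's inequality [7] states that
$$|\Lambda((f_e))|\le\prod_e\|f_e\| .\tag{5}$$
We recall the proof, which works for kernels too. We have
$$\Lambda((f_e))^{2n}\le t\Big(\sum_ef_e^{\otimes2n}\Big)\le\Big(\sum_e\|f_e\|^{2n}\Big)^m,$$
because the middle term expands into a sum of $2n$-th powers. Letting $n\to\infty$ gives $|\Lambda|\le\max_e\|f_e\|^m$, and rescaling the $f_e$ gives (5).

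Taking $f_e=\delta_e$ in (5) shows that $H$ maps homomorphically to an edge. So $H$ is bipartite, with sides $A$ and $B$, say. A cut involution of a connected graph fixes a vertex, so it preserves the sides.

In the seminorming case we also have $t\ge0$. Indeed, on diagonal $2\times2$ matrices the seminorm is proportional to $|a^m+b^m|^{1/m}$. If $m$ were odd, it would vanish at $(1,-1)$ yet differ at $(1,1)$ and $(2,0)$, which is impossible. So $m$ is even. If $t(f)<0$, the monic polynomial $s\mapsto t(f+s\mathbf1)$ has two distinct real roots. This forces $\|\mathbf1\|=0$, a contradiction.

By the AM–GM inequality, (5) now gives
$$\Lambda((f_e))\le\frac1m\sum_et(f_e).\tag{6}$$
This holds for nonnegative $f_e$ in the weakly norming case, and for all $f_e$ in the seminorming case.

**Proposition 5.1.** *If $H$ is weakly norming, its cut involutions generate an edge-transitive group. If $H$ is seminorming, its stable involutions generate an edge-transitive group, and every twin class has size one or even size.*

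*Proof.* For distinct edges $e,e'$, let $P_{ee'}(x,y)$ be the value of $\Lambda$ with $x$ on $e$ and $e'$ and with $y$ elsewhere. Fix $\emptyset\ne D\subsetneq E$. Put $c_e=1$ for $e\in D$ and $c_e=-1$ otherwise.

Apply (6) to $f_e=y+sc_ex$ for small $|s|$. Here $x$ is arbitrary, and $y$ is strictly positive in the weakly norming case and arbitrary in the seminorming case. Equality holds at $s=0$, so the coefficient of $s^2$ in the right side minus the left side is nonnegative. That coefficient is $\sum_{\{e,e'\}}(1-c_ec_{e'})P_{ee'}(x,y)$. Hence
$$\sum_{e\in D,\ e'\notin D}P_{ee'}(x,y)\ge0 .\tag{7}$$
In the weakly norming case this extends to all $y\ge0$ by continuity.

By Lemma 2.1, one summand of (7) is always nonnegative, with $x$ free. By Theorem 3.1, a cut involution exchanges the corresponding edges $e\in D$ and $e'\notin D$. In the seminorming case $y$ is also free, so this involution is stable. As $D$ was arbitrary, both transitivity claims follow. In particular, degrees are constant on each side.

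Now let $H$ be seminorming, and let $u$ be a vertex of degree $d$ with a twin other than itself. Let $D$ be the set of edges at $u$. We claim that the nonnegative summand of (7) can be chosen with $e=uv$ and $e'=u'v$, where $u'$ is a twin of $u$.

If $d=1$, then $H$ is a star and every summand has this form. If $d\ge2$, take $\Omega=\{\pm1\}^2$ with coordinate functions $\xi,\eta$, and put
$$x(a,b)=\xi(a)\eta(b)+\eta(a)\xi(b),\qquad y(a,b)=1+\tau\,\xi(a)\xi(b).$$
Averaging over $\eta$ shows that $P_{ee'}=0$ when $e$ and $e'$ are disjoint. For $e=uv$ and $e'=u'v$, it gives
$$P_{ee'}=\mathbb E\Big[\xi_u\xi_{u'}\prod_{ab\in E\setminus\{e,e'\}}(1+\tau\xi_a\xi_b)\Big]=\big(|N(u)\cap N(u')|-1\big)\tau^2+O(\tau^3),$$
where the $\xi_a$ are independent uniform signs. The coefficient of $\tau^2$ is $d-1>0$ when $u'$ is a twin of $u$, and lies in $[0,d-2]$ otherwise. For small $\tau$, the last part of Lemma 2.1 proves the claim.

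So a stable involution exchanges $uv$ and $u'v$, and hence exchanges $u$ and $u'$. These two vertices lie in opposite halves, so their common neighbourhood lies in $S$. The involution preserves their twin class. It fixes no member of that class, because $S$ is independent. The class therefore has even size. ∎

## 6. From cut involutions to reflection groups

We use the following standard facts [8, Chapter 1]. Let $\Phi$ be a finite set of unit vectors in a Euclidean space, invariant under the reflections $s_\alpha$ for $\alpha\in\Phi$. These reflections generate a finite group $W$. A vector $x_0$ orthogonal to no member of $\Phi$ determines
$$\Phi^+=\{\alpha\in\Phi:\langle\alpha,x_0\rangle>0\},\qquad C=\{x:\langle x,\alpha\rangle\ge0\text{ for all }\alpha\in\Phi^+\}.$$
Every $W$-orbit meets the *closed chamber* $C$ exactly once. The stabiliser of a point of $C$ is generated by the simple reflections that fix it. If $\langle p,\alpha\rangle\langle q,\alpha\rangle\ge0$ for all $\alpha\in\Phi$, then $p$ and $q$ lie in a common closed chamber: take $x_0$ close to $p+q$.

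The *fold onto $L$* of a cut involution $\sigma$ is the endomorphism of $H$ that equals $\sigma$ on $R$ and the identity elsewhere. A cut involution is *elementary* if its halves are nonempty and connected. Every cut involution is the product of its *elementary factors*: each factor exchanges one component of $H[L]$ with its image and fixes all other vertices.

For bipartite graphs with sides $A,B$ and $A',B'$, the product $H\times H'$ has sides $A\times A'$ and $B\times B'$, and adjacency is required in both coordinates. A product of reflection graphs is a reflection graph for the product group.

**Proposition 6.1.** *Let $H$ be connected, bipartite and twin-free. Suppose that the group $\Gamma$ generated by its cut involutions is edge-transitive. Then there are an orthogonal action of $\Gamma$ on a Euclidean space $Y$ and an equivariant map $\rho:V\to Y$ such that:*

- *$\rho$ is injective on each side;*
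- *every elementary cut involution acts as a reflection $s_\alpha$, and its halves are $\{v:\langle\rho(v),\alpha\rangle>0\}$ and $\{v:\langle\rho(v),\alpha\rangle<0\}$.*

*Proof.* We use induction on $|V|$. If $\Gamma$ is trivial, then $H$ is an edge and we take $Y=0$. Assume that $\Gamma$ is nontrivial.

*Step 1: a reflection representation.* Let $\sigma$ be elementary, with halves $L,R$. By the Perron–Frobenius theorem, the largest adjacency eigenvalue $\lambda_\sigma$ of $H[L]$ is simple and has a positive eigenvector. Extend this eigenvector to $\alpha_\sigma\in\mathbb R^V$ with $\sigma\alpha_\sigma=-\alpha_\sigma$, and normalise it to length one. It is positive on $L$, negative on $R$ and zero on $S$.

Restriction to $L$ identifies $\{h\in\mathbb R^V:\sigma h=-h\}$ with $\mathbb R^L$. Under this identification the adjacency operator of $H$ acts as that of $H[L]$. In particular, $\alpha_\sigma$ is a $\lambda_\sigma$-eigenvector of $H$.

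Put
$$\lambda=\max_\sigma\lambda_\sigma,\qquad \Phi=\{\pm\alpha_\sigma:\lambda_\sigma=\lambda\},\qquad Y_1=\operatorname{span}\Phi .$$
The group $\Gamma$ permutes $\Phi$. For $h\in Y_1$ and elementary $\sigma$, the vector $h-\sigma h$ lies in the $\lambda$-eigenspace and is negated by $\sigma$. It is therefore zero if $\lambda_\sigma<\lambda$, and a multiple of $\alpha_\sigma$ if $\lambda_\sigma=\lambda$. Accordingly, $\sigma$ acts on $Y_1$ either trivially or as $s_{\alpha_\sigma}$. So $\Gamma$ acts on $Y_1$ as the reflection group $W$ of $\Phi$.

Let $\rho_1(v)$ be the orthogonal projection to $Y_1$ of the indicator of $v$. Then $\rho_1$ is equivariant, and $\langle\rho_1(v),\alpha\rangle=\alpha(v)$ for $\alpha\in\Phi$.

Fix an edge $ab$ with $a\in A$. No edge joins opposite halves, so $p=\rho_1(a)$ and $q=\rho_1(b)$ lie in a common closed chamber $C$, determined by some $x_0$. Let $H_1$ be the bipartite graph whose sides are disjoint copies of $Wp$ and $Wq$, with edges $(wp,wq)$ for $w\in W$. By edge-transitivity, $\rho_1$ maps $H$ homomorphically onto $H_1$. In particular, $H_1$ is connected.

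*Step 2: a product decomposition.* Put $V_0=\rho_1^{-1}(C)$ and $H_0=H[V_0]$. Then $V_0$ consists of the fibre of $A$ over $p$ and the fibre of $B$ over $q$. It is a proper subset of $V$, because each $\alpha\in\Phi$ takes both signs.

For each $\alpha\in\Phi^+$, choose an elementary $\sigma$ with $\alpha_\sigma=\pm\alpha$, and let $\varphi_\alpha$ be its fold onto $\{\alpha>0\}$. Start with $r=\mathrm{id}$. While $\alpha(r(v))<0$ for some $v$ and some $\alpha\in\Phi^+$, replace $r$ by $\varphi_\alpha\circ r$. Each step strictly increases $\sum_v\langle\rho_1(r(v)),x_0\rangle$, so the process stops. The result is a homomorphism $r:H\to H_0$ that fixes $V_0$ pointwise. In particular, $H_0$ is connected.

No $\alpha\in\Phi$ takes both signs on a translate $\gamma V_0$, where $\gamma\in\Gamma$. So each $\varphi_\alpha$ agrees on $\gamma V_0$ with an element of $\Gamma$, and maps it to another translate. The same is then true of $r$. Hence $r$ restricts to an isomorphism $H[\gamma V_0]\to H_0$. The translates $\gamma V_0$ are exactly the preimages of the edges of $H_1$. Therefore
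$$(\rho_1,r):H\longrightarrow H_1\times H_0$$
is an isomorphism. Twins in $H_0$ would give twins in $H$, so $H_0$ is twin-free.

*Step 3: the action respects the product.* Let $\gamma\in\Gamma$ have image $w\in W$. In product coordinates it has the form $(x,y)\mapsto(wx,\gamma_x(y))$. For each edge $xx'$ of $H_1$, the pair $(\gamma_x,\gamma_{x'})$ is a side-preserving automorphism of $H_0$.

Since $H_0$ is twin-free, such an automorphism is determined by its action on either side. Since $H_1$ is connected, all these automorphisms therefore coincide. Thus $\gamma=(w,\gamma_0)$, where $\gamma\mapsto\gamma_0$ is a homomorphism $\Gamma\to\operatorname{Aut}(H_0)$ with edge-transitive image.

Let $\sigma$ be elementary, with halves $L,R$.

- If $\lambda_\sigma=\lambda$, then the fixed set $\{\alpha_\sigma=0\}$ is a nonempty union of fibres of $\rho_1$. So $\sigma_0$ fixes one side of $H_0$ pointwise, and $\sigma_0=\mathrm{id}$.
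- If $\lambda_\sigma<\lambda$, then $\sigma=(\mathrm{id},\sigma_0)$. Here $\sigma_0=\sigma|_{V_0}$ is a nontrivial cut involution with halves $L_0=L\cap V_0$ and $R_0=R\cap V_0$, and $L\cup R=r^{-1}(L_0\cup R_0)$. The set $r(L)$ is connected and contains $L_0$, so $r(L)=L_0$. Likewise $r(R)=R_0$. Thus $\sigma_0$ is elementary, $L=r^{-1}(L_0)$ and $R=r^{-1}(R_0)$.

*Step 4: induction.* By Step 3, the cut involutions of $H_0$ generate an edge-transitive group. Let $Y_0,\rho_0$ be given by induction. Then $Y=Y_1\oplus Y_0$ and $\rho=(\rho_1,\rho_0\circ r)$ have the required properties, by the two cases in Step 3. ∎

**Removing twins.** Let $H$ be connected and bipartite, and suppose that its cut involutions generate an edge-transitive group. Its twin classes have a common size $a$ in $A$ and a common size $b$ in $B$. Identifying twins gives a connected twin-free graph $\bar H$ with
$$H\cong\bar H\times K_{a,b}.\tag{8}$$

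Let $\sigma$ be a cut involution of $H$. Any twin class contained in neither half is $\sigma$-invariant. Indeed, either it contains a fixed vertex, or it meets both halves, in which case its neighbourhood is fixed pointwise. So $\sigma$ induces a cut involution $\bar\sigma$ of $\bar H$, possibly the identity. Hence Proposition 6.1 applies to $\bar H$.

## 7. The classification of graph norms

**Proof of Theorem B.** Section 5 proves that (1) implies (2). That (3) implies (1) is [2, Theorem 1.2].

Assume (2), and apply Proposition 6.1 to $\bar H$. Its group acts on $Y$ as a finite reflection group $W$. The unit normals of the elementary involutions form an invariant set, and none of the corresponding hyperplanes strictly separates the ends of an edge. So the images $p,q$ of the ends of an edge lie in a common closed chamber.

By edge-transitivity and injectivity, $\bar H$ is the graph with sides $Wp,Wq$ and edges $(wp,wq)$. The stabilisers of $p$ and $q$ are generated by simple reflections, so $\bar H$ is a reflection graph. Also $K_{a,b}$ is a reflection graph, for the group $S_a\times S_b$ with subgroups $S_{a-1}\times S_b$ and $S_a\times S_{b-1}$. The decomposition (8) shows that $H$ is a reflection graph. ∎

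**Proof of Theorem C.** Necessity was proved in §5. Assume the three conditions, and call a fold of a stable involution a *stable fold*.

*Claim: some composition of stable folds maps $H$ onto a single edge.*

Let $Y,\rho$ be given by Proposition 6.1 for $\bar H$. Let $\Phi^*$ consist of the unit normals of all elementary factors of the involutions $\bar\sigma$ with $\sigma$ stable. By (8), every side-preserving automorphism of $\bar H$ lifts to $H$. Conjugation preserves stability, so $\Phi^*$ is invariant under its own reflections. They generate a group $W^*$. By the transitivity assumption, each side of $\bar H$ maps under $\rho$ to a single $W^*$-orbit.

Fix a generic $x_0$, with closed chamber $C^*$ for $W^*$. For each stable $\sigma$, choose as a half of $\bar\sigma$ the union of those halves of its elementary factors that lie on the same side as $x_0$. The fold onto this half strictly increases $\langle\rho(v),x_0\rangle$ for every vertex $v$ that it moves.

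This fold is induced by a fold of $\sigma$. Indeed, a vertex that $\sigma$ moves to a twin has all its neighbours in $S$, so each exchanged pair of twins can be split between the halves either way.

As in Step 2 above, some composition of these folds maps $\bar H$ into $\rho^{-1}(C^*)$. That set has exactly one vertex on each side. So a composition of stable folds maps $A$ into one twin class and $B$ into one twin class.

Suppose that the image contains distinct twins $u,u'\in A$. Then $a$ is even. Pair up all the vertices of $A$ within their twin classes, pairing $u$ with $u'$. Exchanging all these pairs and fixing $B$ is a stable involution. Its fold preserves twin classes and identifies $u$ with $u'$. Repeating this, and doing the same on $B$, proves the claim.

Now fix kernels $f,g$, and choose $\chi:E\to\{f,g\}$ to maximise $|\Lambda(\chi)|$. If $\varphi_L,\varphi_R$ are the two folds of a stable involution, the Cauchy–Schwarz inequality gives
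$$\Lambda(\chi)^2\le\Lambda(\chi\circ\varphi_L)\,\Lambda(\chi\circ\varphi_R).$$
So the set of maximisers is closed under composition with stable folds. By the claim, it contains a constant map. Hence $|\Lambda(\chi)|\le\max\{|t(f)|,|t(g)|\}$ for every $\chi$.

Thus $|t|$ satisfies inequality (1) from the proof of Proposition 2.2. The argument following that inequality shows that $|t|^{1/m}$ is a seminorm.

If $H$ is a star, this seminorm vanishes on every kernel with zero row integrals, so it is not a norm. Otherwise all degrees are at least two, and $H$ contains a cycle $C_{2\ell}$. Applying (5) with $f$ on this cycle and $\mathbf1$ elsewhere gives $t_{C_{2\ell}}(f)\le\|f\|^{2\ell}$. The left side is the sum of the $2\ell$-th powers of the eigenvalues of $f$, which is positive unless $f=0$ almost everywhere. So the seminorm is a norm. ∎

### Two counterexamples

Let $T(n,k)$ be obtained from $K_n$ by replacing each edge with $k$ internally disjoint paths of length two. For $n\ge3$, its twin classes are the single branch vertices and the $k$-sets of midpoints belonging to one edge of $K_n$.

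**Corollary 7.1.** *The stable involutions of $T(3,3)$ generate an edge-transitive group, but $T(3,3)$ is not seminorming.*

*Proof.* Let $\{i,j,\ell\}$ be the branch vertices. Exchange $i$ and $j$, exchange the $i\ell$-paths with the $j\ell$-paths by any bijection, and fix everything else. This is a stable involution. These involutions induce $S_3$ on the branch vertices, and a product of two of them can permute the $i\ell$-paths arbitrarily. So they generate an edge-transitive group. However, there are twin classes of size three, and Theorem C applies. ∎

**Corollary 7.2.** *The graph $T(n,2)$ is norming for every $n\ge3$, but $T(5,2)$ is not a stable reflection graph.*

*Proof.* Exchanging all pairs of twins is a stable involution. Each transposition $(ij)$ of the branch vertices also extends to a stable involution: fix the midpoints of the $ij$-paths, exchange the $i\ell$-paths with the $j\ell$-paths for each other $\ell$, and exchange the two paths on every pair disjoint from $\{i,j\}$. Together these generate an edge-transitive group, so $T(n,2)$ is norming by Theorem C.

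Suppose that $T(5,2)$ is a stable reflection graph for $W$. Then $W$ acts simply transitively on the $40$ edges, so $|W|=40$ and $W$ is $2$-transitive on the five branch vertices. A group of order $40$ has a normal Sylow $5$-subgroup. Hence the image of $W$ in $S_5$ lies in the affine group of $\mathbb F_5$, and by $2$-transitivity it is the whole affine group. The involutions of that group generate only the maps $x\mapsto\pm x+c$. This is impossible, since $W$ is generated by involutions. ∎
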